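\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref,fullpage}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bG}{\overline{G}}
\newcommand{\bH}{\overline{H}}
\newcommand{\bB}{\overline{B}}
\newcommand{\bL}{\overline{\mathcal L}}
\newcommand{\lot}{\otimes^{\mathbf L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Cohomological finite generation for quantum groups at roots of unity}
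\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantum analogue of the theorem of Touz\'e and van der Kallen. The cohomology of a quantum group at a root of unity is finitely generated whenever the coefficient algebra is finite over the Frobenius twist of a finitely generated commutative algebra. For quantum $\GL_n$ this holds at roots of unity of every order and in every characteristic. For the other Lie types we need the usual restrictions on both. We also determine which quantum subgroups have this property.
\end{abstract}

\maketitle

\section{Introduction}

Touz\'e and van der Kallen \cite{TvdK} extended Hilbert's finiteness theorem from invariants to the whole cohomology ring. This paper proves the corresponding theorem for quantum groups at roots of unity. Our main example is the quantum general linear group, whose polynomial representations underlie the quantum polynomial functors of Hong and Yacobi \cite{HY} and of Buciumas and Ko \cite{BK}.

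The classical theorem says that $\rH^*(\bG,Z)$ is a finitely generated algebra whenever a reductive group $\bG$ acts on a finitely generated commutative algebra $Z$. It contains the theorem of Friedlander and Suslin \cite{FS} on finite group schemes, for which strict polynomial functors were invented. Both proofs depend on universal cohomology classes, and these classes are built by composing polynomial functors with Frobenius twists.

Such applications are a principal reason for quantizing polynomial functors. Buciumas and Ko \cite{BK} construct a composition and propose to study the role of the quantum Frobenius twist in cohomology. Deturck \cite{De1,De2} has quantized some of the classical $\Ext$ computations and Troesch complexes. The difficulty, explained in \cite{BK}, is that the $R$-matrix changes each time a functor is applied. Symmetric and divided powers of a general module are therefore poorly behaved, and the classical construction of the universal classes has no evident counterpart.

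We take a different route. Let $G$ be a quantum group at a root of unity, $G_1$ its Frobenius kernel, and $\bG=G/G_1$ the corresponding reductive group. We call a $G$-algebra \emph{Frobenius finite} if it is a finitely generated module over the Frobenius twist of a finitely generated commutative $\bG$-algebra. Quantum affine spaces, quantum matrix algebras and reflection equation algebras are examples, as are their braided tensor products and quotients. We show in Theorem \ref{thm:main} that $\rH^*(G,A)$ is a finitely generated left noetherian algebra for every Frobenius finite $A$, and that $\rH^*(G,M)$ is a finitely generated module over it for every finitely generated equivariant $A$-module $M$. A quantum subgroup $H\subseteq G$ has the same property exactly when its image in $\bG$ has finitely generated invariants. For quantum $\GL_n$ there is no restriction on the order of the root of unity or on the characteristic. The restrictions in the other types are listed in \S\ref{sub:groups}.

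Earlier work concerns finite quantum groups with finite dimensional coefficients. The cohomology of $G_1$ in characteristic zero was studied by Ginzburg and Kumar \cite{GK} and by Bendel, Nakano, Parshall and Pillen \cite{BNPP}. Drupieski \cite{Dr} considered positive characteristic and proved finite generation for higher Frobenius--Lusztig kernels in special cases. These results are instances of a conjecture of Etingof and Ostrik \cite{EO}. For finite $H$ and $A=k$, our theorem gives that conjecture for every finite quantum subgroup of $G$ (Corollary \ref{cor:finite}).

The new ingredient is Theorem \ref{thm:resolution}. It provides a resolution of the trivial module by $G$-modules that are projective over $G_1$. A polynomial ring acts on this resolution by chain maps, compatibly with $G$, and the dual of the resolution is finitely generated over that ring. Since the action exists on the complex itself, we never have to produce permanent cycles in a spectral sequence. The cohomology of $G$ becomes the hypercohomology of $\bG$ with coefficients in a finitely generated differential graded module, and \cite{TvdK} applies.

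Several ideas in the construction come from elsewhere. The passage from a finite resolution over a regular ring to an infinite one over a quotient is due to Shamash and Eisenbud, and we use it in the form given by Avramov and Buchweitz \cite{AB}. Its use for Hopf algebras is developed by Negron and Pevtsova \cite{NP}. The closest precedent is the equivariant formality theorem of Arkhipov, Bezrukavnikov and Ginzburg \cite{ABG}, proved in characteristic zero with the De Concini--Kac algebra and the Steinberg module. The trick of tensoring with the Steinberg module goes back to Andersen and Haboush. Our regular ring is Majid's reflection equation algebra \cite{Maj}, which is defined by the $R$-matrix alone and so carries an action of $G$ over any field.

The paper is organized as follows. Section \ref{sec:prelim} collects the facts about quantum groups that we need. In Section \ref{sec:RE}, we show that the reflection equation algebra is a deformation of the small quantum group over which the trivial module has finite projective dimension. In Section \ref{sec:resolution}, we construct the resolution. In Section \ref{sec:fg}, we prove finite generation and give two applications. Section \ref{sec:remarks} explains which cases are left open.

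\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is an algebraically closed field. A quantum group $G$ is given by a Hopf algebra $\cO(G)$, with counit $\epsilon$ and antipode $S$. A $G$-module is a right $\cO(G)$-comodule, and $\rH^*(G,M)=\Ext^*_G(k,M)$. A $G$-algebra is an algebra in the category of $G$-modules. An \emph{equivariant} module over it is a left module in that category. A \emph{subgroup} of $G$ is given by a quotient Hopf algebra. We write $a_1\otimes a_2$ for coproducts and $m_0\otimes m_1$ for coactions. A functional $f\in\cO(G)^*$ acts on a $G$-module by $fm=m_0f(m_1)$.

\subsection{Braidings}

A coquasitriangular structure is a convolution invertible bilinear form $r$ on $\cO(G)$ such that
\begin{equation}\label{eq:cqt}
\begin{gathered}
r(ab,c)=r(a,c_1)r(b,c_2),\qquad r(a,bc)=r(a_1,c)r(a_2,b),\\
r(a_1,b_1)\,a_2b_2=b_1a_1\,r(a_2,b_2).
\end{gathered}
\end{equation}
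It satisfies $r^{-1}(a,Sb)=r(a,b)=r(Sa,Sb)$ and the Yang--Baxter equation $r_{12}r_{13}r_{23}=r_{23}r_{13}r_{12}$. It defines a braiding $c_{M,N}(m\otimes n)=n_0\otimes m_0\,r(m_1,n_1)$ on $G$-modules. See \cite[Chapters 2 and 9]{Maj}.

\subsection{Quantum groups at roots of unity}\label{sub:groups}

Fix an integer $\ell\geq2$. From now on $G$ belongs to one of two families.

\smallskip
\noindent\textbf{Case A.} Let $v\in k^\times$ have order $\ell$. Then $G$ is the quantum general linear group of Dipper and Donkin \cite{DD}, and $\bG=\GL_n$. Thus $\cO(G)$ is obtained by inverting the quantum determinant in the FRT bialgebra, with generators $x_{ij}$, of the $R$-matrix
\[
R(e_i\otimes e_j)=\begin{cases} v\,e_j\otimes e_i & \text{if } i\leq j,\\ e_j\otimes e_i+(v-1)\,e_i\otimes e_j&\text{if } i>j.\end{cases}
\]
We take $n$ even. This loses nothing, since our theorem covers subgroups and quantum $\GL_{n-1}$ is a subgroup of quantum $\GL_n$. Write the largest odd divisor of $\ell$ as $1+2s$. We use the form $r$ whose braiding on the defining module $V$ is $v^sR$.

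\smallskip
\noindent\textbf{Case B.} Let $\bG$ be a simple, simply connected group, and let $q\in k^\times$ have order $\ell$. Assume that $\ell$ is odd, prime to the determinant of the Cartan matrix, and prime to $3$ in type $G_2$. Assume that $\operatorname{char}k$ is zero or very good for $\bG$. Then $\cO(G)$ is the algebra of matrix coefficients of the finite dimensional integrable type $1$ modules over Lusztig's divided power quantum group. The form $r$ comes from the universal $R$-matrix, with the exponents in $q^{(\lambda,\mu)}$ read in $\mathbb Z/\ell$.

\begin{rem}
For $v=q^2$, the bialgebra $A_q(n,n)$ of \cite{HY,BK} is a cocycle twist of the FRT bialgebra in Case A \cite{AST}. The two categories of comodules are therefore monoidally equivalent. Under this equivalence, the $e$-Hecke pairs of \cite{BK} are the finite dimensional polynomial modules of degree $e$. The Dipper--Donkin form avoids signs at roots of unity of even order.
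\end{rem}

Let $T$ be the maximal torus, $X$ its character lattice, and $B^\pm\subset G$ the two standard Borel subgroups. The algebras $\cO(B^\pm)$ are bigraded by left and right $T$-weights. If the bidegree $(\lambda,\mu)$ occurs, then $\pm(\lambda-\mu)$ is a sum of simple roots, and the number of summands is called the \emph{height}. Height is a grading of Hopf algebras. The part of height zero has a basis of grouplike elements $e^\lambda$, $\lambda\in X$.

\begin{prop}\label{prop:facts}
The following hold in both cases.
\begin{enumerate}
\item $\cO(\bG)$ is a central Hopf subalgebra of $\cO(G)$, over which $\cO(G)$ is finitely generated and projective. Its images in $\cO(B^\pm)$ are the coordinate rings of opposite Borel subgroups $\bB^\pm\subset \bG$.
\item $r(z,a)=r(a,z)=\epsilon(z)\epsilon(a)$ for $z\in\cO(\bG)$ and $a\in\cO(G)$.
\item $\cO(B^\pm)$ is an iterated Ore extension of the group algebra $k[X]$, with bihomogeneous generators and with twisting maps that are automorphisms.
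\item The form $r$ factors through $\cO(B^+)\otimes\cO(B^-)$. There is a bicharacter $\beta$ of $X$ such that $r(e^\lambda,-)$ and $r(-,e^\lambda)$ act on vectors of weight $\mu$ by $\beta(\lambda,\mu)$ and $\beta(\mu,\lambda)$, respectively. If $\beta(\lambda,\mu)\beta(\mu,\lambda)=1$ for all $\lambda$, then $\mu\in\ell X$.
\item Let $\fm$ be the augmentation ideal of $\cO(\bG)$, and define the Frobenius kernel by $\cO(G_1)=\cO(G)/\fm\cO(G)$. The Steinberg module $\St$ is a $G$-module that is simple and projective over $G_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider Case A. Parts (1) and (5) are in \cite{DD} and \cite[Chapter 3]{Do}; the coordinates on $\bG$ are the $x_{ij}^\ell$. For (3), the diagonal entries are invertible and normal in $\cO(B^\pm)$, and one adjoins the remaining entries in lexicographic order.

The formula for $R$ shows that $r(x_{ij},x_{kl})=0$ unless $i\leq j$ and $k\geq l$. It also shows that $r(x_{ij},-)$ and $r(-,x_{ij})$ act on $V$ with square zero if $i\neq j$, and diagonally by powers of $v$ if $i=j$. Together with \eqref{eq:cqt} this gives (2) and the first two assertions of (4). On the standard basis of $X$ we have
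\[
\beta(\varepsilon_i,\varepsilon_j)\beta(\varepsilon_j,\varepsilon_i)=v^{\delta_{ij}+1+2s}.
\]
The matrix of exponents has determinant $1+n(1+2s)$. This number is odd and congruent to $1$ modulo $1+2s$, so it is prime to $\ell$. This completes (4).

Consider Case B. Parts (1) and (5) are the standard properties of the Frobenius map and the Steinberg module; see \cite{Lu90,AW}. The algebra $\cO(B^\pm)$ is the smash product of $k[X]$ with the graded dual of $U^\pm$. The dual of Lusztig's integral PBW basis consists, up to units, of ordered monomials in the dual root vectors \cite[38.2]{Lu}. The Levendorskii--Soibelman relations \cite[\S9]{DP} therefore hold integrally and give (3). The quasi-$R$-matrix is a product over the positive roots of series whose $m$-th term is a multiple of $[m]_\alpha!\,F_\alpha^{(m)}\otimes E_\alpha^{(m)}$. Only terms with $m<\ell$ survive, and for $0<m<\ell$ both factors annihilate the modules inflated from $\bG$. This gives (2) and, after replacing $r$ by $r_{21}^{-1}$ if necessary, (4) with $\beta(\lambda,\mu)=q^{\pm(\lambda,\mu)}$. For the last assertion of (4), take $\lambda$ to be a simple root.
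\end{proof}

We regard $\bG$-modules as $G$-modules and call them \emph{Frobenius twists}. By Proposition \ref{prop:facts}(2), the ordinary flip $E\otimes M\to M\otimes E$ is a $G$-map whenever $E$ is a Frobenius twist. We use this without further comment. We write $u=\cO(G_1)^*$ for the small quantum group, so that $G_1$-modules are left $u$-modules.

\begin{lem}\label{lem:weights}
If all weights of a $G$-module $M$ lie in $\ell X$, then $G_1$ acts trivially on $M$.
\end{lem}

\begin{proof}
In Case B no simple root lies in $\ell X$. Hence $E_i$ and $F_i$ act by zero, while $K_i$ acts by $1$.

In Case A we may assume that $M$ is finite dimensional. After tensoring with a power of the determinant of $\bG$, we may assume that it is polynomial and homogeneous of degree $\ell d$. Then $M$ is a module over $S_v(n,\ell d)/J$, where $S_v(n,\ell d)$ is the quantum Schur algebra and $J$ is generated by the weight idempotents $1_\lambda$ with $\lambda\notin\ell X$. The Frobenius map gives a surjection from this quotient onto the classical Schur algebra $S(n,d)$. It is enough to show that this surjection is an isomorphism.

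By \cite[3.9]{BLM}, $S_v(n,\ell d)$ has a basis of monomials $m_A$, indexed by the $n\times n$ matrices $A$ of nonnegative integers with sum $\ell d$. The monomial $m_A$ is a product of divided powers $E_h^{(a)}$, $F_h^{(a)}$ and the idempotent of the column sums of $A$. Every off-diagonal entry of $A$ occurs as an exponent $a$. If $\ell\nmid a$, the corresponding factor changes weights by an element outside $\ell X$, so $m_A\in J$. If $\ell$ divides all off-diagonal entries but not all diagonal ones, the idempotent lies in $J$. Thus the quotient is spanned by the $m_A$ with $A$ divisible by $\ell$, and there are $\dim S(n,d)$ of these.
\end{proof}

\subsection{Subgroups and Frobenius finite algebras}

Let $H$ be a subgroup of $G$. The image of $\cO(\bG)$ in $\cO(H)$ is the coordinate ring of a closed subgroup scheme $\bH\subseteq\bG$. Define $H_1$ by $\cO(H_1)=\cO(H)/\fm\cO(H)$. It is a subgroup of $G_1$. We again call $\bH$-modules, viewed as $H$-modules, Frobenius twists.

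\begin{lem}\label{lem:subgroup}
\begin{enumerate}
\item $\cO(H)$ is flat over $\cO(\bH)$.
\item For every $H$-module $M$, the invariants $M^{H_1}$ form the largest submodule of $M$ that is a Frobenius twist.
\item If $I$ is an injective $H$-module, then $I$ is injective over $H_1$ and $I^{H_1}$ is injective over $\bH$.
\item Projective $G_1$-modules are projective over $H_1$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $\cO(H)$ is finite over $\cO(\bH)$, hence noetherian. A noetherian Hopf algebra is faithfully flat over each central Hopf subalgebra \cite{Sch}. By \cite{Ta}, faithful flatness implies that $\cO(H)^{H_1}=\cO(\bH)$ and that $\cO(H)$ is coflat, hence injective, over $\cO(H_1)$. This gives (1), (2) and the first half of (3). The second half holds because $(-)^{H_1}$ is right adjoint to an exact functor. Part (4) follows from the freeness of a finite dimensional Hopf algebra over its Hopf subalgebras \cite{NZ}.
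\end{proof}

\begin{defn}\label{def:ff}
An $H$-algebra $A$ is \emph{Frobenius finite} if there are a finitely generated commutative $\bH$-algebra $Z$ and a homomorphism of $H$-algebras $Z\to A$ that makes $A$ a finitely generated left $Z$-module.
\end{defn}

Finite dimensional $H$-algebras are Frobenius finite, and so is $\cO(G)$ with the translation action. In Case A, the quantum $m\times n$ matrix algebra generated by the first $m$ rows of $(x_{ij})$ is finite over the algebra generated by the corresponding $x_{ij}^\ell$. For $m=1$ this is the quantum symmetric algebra of $V$. The class of Frobenius finite $G$-algebras is closed under quotients and braided tensor products, and its members remain Frobenius finite over every subgroup.

We say that an affine group scheme $\bH$ of finite type over $k$ \emph{has finitely generated invariants} if $Z^{\bH}$ is finitely generated for every finitely generated commutative $\bH$-algebra $Z$. Reductive groups and finite group schemes have this property. We will use the following classical result.

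\begin{thm}[Touz\'e and van der Kallen \cite{TvdK}]\label{thm:TvdK}
Suppose that $\bH$ has finitely generated invariants. Let $Z$ be a finitely generated commutative $\bH$-algebra and $N$ a finitely generated equivariant $Z$-module. Then $\rH^*(\bH,Z)$ is a finitely generated graded commutative algebra, and $\rH^*(\bH,N)$ is a finitely generated module over it.
\end{thm}

The assertion about $N$ follows from the one about algebras, applied to the square zero extension $Z\oplus N$.

\section{The reflection equation algebra}\label{sec:RE}

\subsection{Definition}

The reflection equation algebra $\cL$ is the vector space $\cO(G)$ with the adjoint coaction $a\mapsto a_2\otimes S(a_1)a_3$ and the product
\begin{equation}\label{eq:bullet}
a\bullet b=a_2b_2\;r\big(S(a_1)a_3,\,Sb_1\big).
\end{equation}
It is a $G$-algebra, and $\epsilon:\cL\to k$ is a homomorphism of $G$-algebras \cite[\S7.4]{Maj}. By Proposition \ref{prop:facts}(2) we have $z\bullet a=za=a\bullet z$ for $z\in\cO(\bG)$. Thus $\cO(\bG)$, with the conjugation action, is a central $G$-subalgebra over which $\cL$ is finitely generated and projective. In particular $\cL$ is noetherian and Frobenius finite. We put $\bL=\cL/\fm\cL$.

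To study $\cL$ we map it to a larger algebra. Let $\cD$ be the coalgebra $\cO(B^-)\otimes\cO(B^+)$ with the product
\begin{equation}\label{eq:double}
(a\otimes b)(c\otimes d)=r^{-1}(b_1,c_1)\;ac_2\otimes b_2d\;r(b_3,c_3).
\end{equation}
This is a Hopf algebra, the double cross product associated with $r$ \cite[\S7.2]{Maj}. It contains $\cO(\bB^-\times\bB^+)$ as a central Hopf subalgebra. Define
\begin{align*}
\iota&:\cL\to\cD, & \iota(a)&=Sa_1\otimes a_2,\\
\psi&:\cD\to u, & \psi(a\otimes b)(x)&=r^{-1}(x_1,a)\,r(b,x_2).
\end{align*}
The values of $\psi$ lie in $u\subset\cO(G)^*$ by Proposition \ref{prop:facts}(2). The composite $\phi=\psi\iota$ is the Drinfeld map
\begin{equation}\label{eq:phi}
\phi(a)(x)=r(x_1,a_1)\,r(a_2,x_2).
\end{equation}
The next lemma is well known. We include the computation to fix conventions.

\begin{lem}\label{lem:maps}
The maps $\iota$, $\psi$ and $\phi$ are algebra homomorphisms, and the image of $\iota$ is a right coideal of $\cD$. For every $G$-module $M$, the action $\cL\otimes M\to M$ given by $\phi$ is a $G$-map. The same holds with $G_1$ in place of $G$.
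\end{lem}

\begin{proof}
By \eqref{eq:cqt} we can rewrite \eqref{eq:bullet} as $a\bullet b=b_2a_1\,r(a_2,b_3)\,r(a_3,Sb_1)$. Hence
\begin{align*}
\iota(a\bullet b)&=Sa_1Sb_2\otimes b_3a_2\;r(a_3,b_4)\,r(a_4,Sb_1)\\
&=r(a_2,b_3)\;Sa_1Sb_2\otimes a_3b_4\;r(a_4,Sb_1)=\iota(a)\iota(b).
\end{align*}
We also have $\Delta\iota(a)=\iota(a_2)\otimes(Sa_1\otimes a_3)$, so the image is a right coideal.

By \eqref{eq:cqt}, $\psi$ is multiplicative on each tensor factor of $\cD$. Its compatibility with \eqref{eq:double} is the identity
\[
r(b_1,c_1)\,r(b_2,x_1)\,r^{-1}(x_2,c_2)=r^{-1}(x_1,c_1)\,r(b_1,x_2)\,r(b_2,c_2),
\]
which is equivalent to the Yang--Baxter equation evaluated on $b\otimes x\otimes c$.

Finally, $\cL$ is spanned by the images of the $G$-maps $N^*\otimes N\to\cL$ given by matrix coefficients of finite dimensional modules $N$. On $N^*\otimes N\otimes M$ the action is
\begin{equation}\label{eq:monodromy}
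(\operatorname{ev}\otimes1)(1\otimes c_{M,N}c_{N,M}),
\end{equation}
which is a $G$-map. The form $r$ descends to $\cO(G_1)$, so the same formula applies to $G_1$-modules $M$.
\end{proof}

\subsection{The fiber at the identity}

\begin{prop}\label{prop:fiber}
The map $\phi$ induces an isomorphism of algebras $\bL\cong u$.
\end{prop}

\begin{proof}
We have $\phi(z)=\epsilon(z)$ for $z\in\cO(\bG)$, so $\phi$ factors through $\bL$. The induced map is the Drinfeld map of the finite dimensional quasitriangular Hopf algebra $u$. By a theorem of Shimizu \cite{Sh}, this map is bijective provided that every $u$-module whose double braiding with all $u$-modules is the identity is a sum of trivial modules. Let $Y$ be such a module. By \eqref{eq:monodromy}, $\cL$ acts on $Y$ through $\epsilon$.

The $G_1$-module $\cO(G_1)$ is projective, so it is a direct summand of $\cO(G)$. Hence $Y$ is a $G_1$-submodule of some $G$-module $M$. It lies in
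\[
M_0=\{m\in M\mid \phi(a)m=\epsilon(a)m\text{ for all }a\in\cL\}.
\]
The map $a\otimes m\mapsto\phi(a)m-\epsilon(a)m$ is a $G$-map by Lemma \ref{lem:maps}. Restricting it to $N\otimes M$ for a finite dimensional submodule $N\subset\cL$, we get an adjoint $G$-map $M\to{}^*N\otimes M$. The intersection of the kernels of these maps is $M_0$, so $M_0$ is a $G$-submodule.

Let $\lambda$ be dominant, and let $a$ be the diagonal matrix coefficient of a highest weight vector in the simple module of highest weight $\lambda$. The image of $a_1\otimes a_2$ in $\cO(B^-)\otimes\cO(B^+)$ is $e^\lambda\otimes e^\lambda$. By \eqref{eq:phi}, $\phi(a)$ acts on vectors of weight $\mu$ by $\beta(\mu,\lambda)\beta(\lambda,\mu)$, while $\epsilon(a)=1$. The dominant weights generate $X$, so Proposition \ref{prop:facts}(4) shows that all weights of $M_0$ lie in $\ell X$. By Lemma \ref{lem:weights}, $G_1$ acts trivially on $M_0$, and hence on $Y$.
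\end{proof}

\subsection{Regularity at the identity}

\begin{lem}\label{lem:gldim}
The algebra $\cD$ has finite global dimension.
\end{lem}

\begin{proof}
Filter $\cD$ by the sum of the heights in its two factors. If $b\in\cO(B^\pm)$ has bidegree $(\lambda,\mu)$, then $b_1\otimes b_2\otimes b_3$ equals $e^\lambda\otimes b\otimes e^\mu$ plus terms whose middle factor has smaller height. So for $b$ and $c$ of bidegrees $(\lambda,\mu)$ and $(\lambda',\mu')$, the product \eqref{eq:double} becomes
\[
(a\otimes b)(c\otimes d)=\beta(\lambda,\lambda')^{-1}\beta(\mu,\mu')\;ac\otimes bd
\]
in $\operatorname{gr}\cD$. By Proposition \ref{prop:facts}(3), $\operatorname{gr}\cD$ is obtained from $k$ by finitely many skew Laurent and Ore extensions. It therefore has finite global dimension, and so does $\cD$ \cite[7.5.3 and 7.6.18]{MR}.
\end{proof}

\begin{prop}\label{prop:tor}
There is an integer $d$ such that $\Tor_i^{\cL}(Y,k)=0$ for all $i>d$ and all right $\bL$-modules $Y$.
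\end{prop}

\begin{proof}
The restriction of $\iota$ to $\cO(\bG)$ is dual to the morphism
\[
\bB^-\times\bB^+\to\bG,\qquad (x,y)\mapsto x^{-1}y.
\]
This morphism is smooth, and its fiber over the identity is the diagonal copy of the maximal torus, which is a subgroup. With Lemma \ref{lem:subgroup}(1) it follows that $\cD$ is flat over $\cO(\bG)$, and that $\cD_0=\cD/\iota(\fm)\cD$ is a Hopf algebra. It is noetherian, being finite over a finitely generated central subalgebra.

The maps $\iota$ and $\psi$ induce maps $\bL\to\cD_0\to u$, whose composite is bijective by Proposition \ref{prop:fiber}. Thus $\bL$ is a finite dimensional right coideal subalgebra of $\cD_0$. Skryabin \cite[Theorem 6.1]{Sk} proved that a weakly finite Hopf algebra, in particular a noetherian one, is free on both sides over any such subalgebra. Since $\cL$ and $\cD$ are flat over $\cO(\bG)$, we obtain
\[
\cD\lot_{\cL}k\simeq(\cD\lot_{\cL}\bL)\lot_{\bL}k\simeq\cD_0\lot_{\bL}k\simeq\cD_0\otimes_{\bL}k.
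\]
Every right $\bL$-module $Y$ is the restriction of a $\cD$-module, by way of $\psi$. Therefore
\[
\Tor_i^{\cL}(Y,k)\cong\Tor_i^{\cD}(Y,\cD_0\otimes_{\bL}k),
\]
and we can take $d$ to be the global dimension of $\cD$.
\end{proof}

\section{An equivariant resolution of the trivial module}\label{sec:resolution}

We first resolve $k$ by equivariant $\bL$-modules that are projective over $\bL\cong u$. Such a module carries two actions of $u$, one through $\bL$ and one through $G_1\subset G$. The resolution is projective for the first action, whereas we need projectivity for the second. The Steinberg module will convert one into the other.

\subsection{Koszul operators}

There is a morphism $\bG\to\operatorname{Lie}\bG$ that is equivariant for conjugation, sends $1$ to $0$, and is \'etale at $1$. In Case A it is $g\mapsto g-1$. In Case B it exists by \cite[\S9.3]{BR}. Pulling back linear functions gives a $\bG$-submodule
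\[
W\subset\fm,\qquad W\cong(\operatorname{Lie}\bG)^*,
\]
which maps isomorphically onto $\fm/\fm^2$. The zero scheme of $W$ is the disjoint union of the reduced point $1$ and a closed invariant subscheme. Since $\bG$ is reductive, there is an invariant function $f$ that vanishes on the latter and has $f(1)=1$. Put
\[
Q=\cL[f^{-1}].
\]
This is a noetherian $G$-algebra. A basis $w_1,\dots,w_m$ of $W$ is a central regular sequence in $Q$, and $Q/WQ=\bL$.

\begin{lem}\label{lem:pd}
The left $Q$-module $k$ has finite projective dimension.
\end{lem}

\begin{proof}
Let $\Omega$ be the $d$-th syzygy in a resolution of $k$ by finitely generated free modules, with $d$ as in Proposition \ref{prop:tor}. It suffices to show that $\Omega$ is projective after localizing at each maximal ideal of $\cO(\bG)[f^{-1}]$. Away from $\fm$ this holds because $k$ localizes to zero. The algebra $Q_\fm$ is finite over a central noetherian local ring, and its simple modules are those of $\bL$. We have $\Tor_1^{Q_\fm}(Y,\Omega_\fm)=\Tor_{d+1}^{\cL}(Y,k)=0$ for each simple right module $Y$. Hence $\Omega_\fm$ is projective.
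\end{proof}

Let $K=\Lambda W\otimes Q$ be the Koszul algebra. It has exterior generators $\xi_1,\dots,\xi_m$ of homological degree $1$, which commute with $Q$ and satisfy $\partial\xi_i=w_i$. Since $W$ is a Frobenius twist, $K$ is a differential graded (dg) $G$-algebra. The projection $K\to\bL$ is a quasi-isomorphism.

\begin{lem}\label{lem:F}
There are an equivariant dg $K$-module $F$, concentrated in finitely many nonnegative degrees, and an equivariant $K$-linear quasi-isomorphism $F\to k$, such that each $F_i$ is a finitely generated projective $Q$-module.
\end{lem}

\begin{proof}
Start with $K\to k$ and kill the unwanted homology one degree at a time. In degree $i$, consider the cycles that map to zero in $k$. They form a finitely generated equivariant $Q$-module, which is generated by a finite dimensional $G$-submodule $N$. Adjoin a copy of $K\otimes N$, with $N$ in degree $i+1$ and with differential given on $N$ by the inclusion. The limit of this process is an equivariant dg $K$-module $F'$ that resolves $k$ by finitely generated free $Q$-modules.

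Choose $t\geq1$ at least as large as the projective dimension in Lemma \ref{lem:pd}. Then $\partial F'_{t+1}\oplus F'_{>t}$ is an acyclic equivariant dg submodule, and $F'_t/\partial F'_{t+1}$ is projective over $Q$. We take $F$ to be the quotient.
\end{proof}

Let $\Sigma=\Sym(W^*)$, with the dual basis $\chi_1,\dots,\chi_m$ placed in cohomological degree $2$. Its graded dual is the divided power algebra $\Gamma W$, with $W$ in homological degree $2$. The algebra $\Sigma$ acts on $\Gamma W$ by contraction. Suppose that $N$ is a complex of $G$-modules with an equivariant action of $\Lambda W$, in which the $\xi_i$ have degree $1$ and anticommute with the differential. We then write $\Gamma W\otimes N$ for the complex with differential
\begin{equation}\label{eq:twisted}
1\otimes\partial+\sum_i\chi_i\otimes\xi_i .
\end{equation}
The tensor $\sum_i\chi_i\otimes\xi_i$ is invariant, so this is a complex of $G$-modules. The algebra $\Sigma$ acts on it equivariantly by chain maps. We may take $N=\overline F:=F/WF$, because $\partial\xi_i+\xi_i\partial=w_i$ on $F$.

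\begin{lem}\label{lem:shamash}
The complex $\Gamma W\otimes\overline F$ is a resolution of $k$ by finite dimensional equivariant $\bL$-modules that are projective over $\bL$.
\end{lem}

\begin{proof}
Only exactness needs proof, and we follow \cite{AB}. In $K\otimes_QK$ the elements $\eta_i=1\otimes\xi_i-\xi_i\otimes1$ are cycles. Give $\Gamma W\otimes(K\otimes_QF)$ the differential $1\otimes\partial+\sum_i\chi_i\otimes\eta_i$. This complex is the tensor product of $F$ with the Koszul complex $\Gamma W\otimes\Lambda(\eta_1,\dots,\eta_m)$. Hence its homology is $k$, in degree zero.

The projection $K\to\bL$ maps this complex onto $\Gamma W\otimes\overline F$. The map $K\otimes_QF\to\overline F$ is a quasi-isomorphism, since $F$ is a bounded complex of projective $Q$-modules. Filtering by the degree in $\Gamma W$ shows that the map of total complexes is one as well.
\end{proof}

\subsection{The Steinberg functor}

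Put $E=\St^*\otimes\St$. This module is projective over $G_1$. Since $\St$ is simple over $G_1$, the evaluation map $E\to k$ identifies the $G_1$-coinvariants of $E$ with the trivial $G$-module.

\begin{defn}
Let $N$ be a finite dimensional equivariant $\bL$-module. We define $\Theta(N)$ to be the cokernel of
\[
\bL\otimes N\otimes E\to N\otimes E,\qquad a\otimes n\otimes e\mapsto an\otimes e-\phi(a)(n\otimes e).
\]
Here $\phi(a)\in u$ acts through the $G_1$-module structure of $N\otimes E$.
\end{defn}

This map is a $G$-map by Lemma \ref{lem:maps}. So $\Theta$ is a functor to finite dimensional $G$-modules.

\begin{prop}\label{prop:theta}
The functor $\Theta$ is exact and $\Theta(k)=k$. If $N$ is projective over $\bL$, then $\Theta(N)$ is projective over $G_1$.
\end{prop}

\begin{proof}
Let $Y$ be a $G_1$-module, regarded also as an $\bL$-module through $\phi$. Every $G_1$-map $N\otimes E\to Y$ commutes with the operators $\phi(a)$. It therefore factors through $\Theta(N)$ if and only if it is $\bL$-linear for the given action on $N$.

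Both $N$ and $Y$ are $\bL$-modules in the category of $G_1$-modules, by Lemma \ref{lem:maps}. Hence $\Hom_{\bL}(N,Y)$ is a $G_1$-module, with $(hg)(n)=h_2\,g(S^{-1}(h_1)n)$ for $h\in u$. The tensor-Hom adjunction now gives an isomorphism
\begin{equation}\label{eq:adjunction}
\Hom_{G_1}(\Theta(N),Y)\cong\Hom_{G_1}\big(E,\Hom_{\bL}(N,Y)\big),
\end{equation}
natural in $N$ and $Y$.

The functor $\Hom_{G_1}(E,-)$ is exact. If $Y$ is injective over $G_1$, then it is injective over $\bL$ by Proposition \ref{prop:fiber}, so the right side of \eqref{eq:adjunction} is exact in $N$. As this holds for every injective $Y$, the functor $\Theta$ is exact. If $N$ is projective over $\bL$, the right side is exact in $Y$, so $\Theta(N)$ is projective over $G_1$. Finally, $\phi$ is surjective and preserves counits, so $\Theta(k)$ is the space of $G_1$-coinvariants of $E$.
\end{proof}

\begin{thm}\label{thm:resolution}
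There is a bounded complex $P$ of finite dimensional $G$-modules, in nonnegative degrees and with an equivariant action of $\Lambda W$ as above, such that:
\begin{enumerate}
\item each $P_i$ is projective over $G_1$;
\item the complex $\Gamma W\otimes P$ with differential \eqref{eq:twisted} is a resolution of the trivial $G$-module.
\end{enumerate}
\end{thm}

\begin{proof}
Take $P=\Theta(\overline F)$. The operators $\xi_i$ on $\overline F$ commute with $\bL$ and with $G_1$, so the action of $\Lambda W$ descends to $P$. Since $G_1$ acts trivially on $\Gamma W$, we have $\Theta(\Gamma W\otimes\overline F)=\Gamma W\otimes P$ as complexes of $G$-modules. Both assertions now follow from Lemma \ref{lem:shamash} and Proposition \ref{prop:theta}.
\end{proof}

\section{Finite generation}\label{sec:fg}

Let $H$ be a subgroup of $G$. For an $H$-module $M$ we define
\begin{equation}\label{eq:C}
C(M)=\Hom_{H_1}(\Gamma W\otimes P,M)=\Sigma\otimes(M\otimes P^*)^{H_1}.
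\end{equation}
By Lemma \ref{lem:subgroup}(2), this is a cochain complex of $\bH$-modules in nonnegative degrees. It is an equivariant dg module over $\Sigma$.

\begin{prop}\label{prop:hyper}
There is an isomorphism of $\delta$-functors
\[
\rH^*(H,M)\cong\mathbb H^*(\bH,C(M)),
\]
where $\mathbb H^*$ denotes hypercohomology.
\end{prop}

\begin{proof}
By Theorem \ref{thm:resolution} and Lemma \ref{lem:subgroup}(4), $\Gamma W\otimes P$ is a projective resolution of $k$ over $H_1$. So $C$ is an exact functor, and the cohomology of $C(M)$ is $\rH^*(H_1,M)$. The right side is thus a $\delta$-functor, equal to $(M^{H_1})^{\bH}=M^H$ in degree zero. If $I$ is an injective $H$-module, Lemma \ref{lem:subgroup}(3) shows that $C(I)$ is quasi-isomorphic to the injective $\bH$-module $I^{H_1}$. The right side therefore vanishes on injectives in positive degrees, and is the derived functor of $(-)^H$.
\end{proof}

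Now fix a finitely generated commutative $\bH$-algebra $Z$, and put
\[
\mathcal R=\rH^*(\bH,Z\otimes\Sigma),
\]
graded by total degree. Let $\mathcal M$ be the category of all $H$-equivariant $Z$-modules. For $M\in\mathcal M$, the algebra $Z$ acts on $C(M)$ by chain maps, because $H_1$ acts trivially on $Z$. So $C(M)$ is an equivariant dg module over $Z\otimes\Sigma$. By Proposition \ref{prop:hyper}, $\mathcal R$ acts on $\rH^*(H,M)$. We compare this action with the cup product.

\begin{lem}\label{lem:cup}
Let $x\in\mathcal R$ be homogeneous, and put $\rho(x)=x\cdot1\in\rH^*(H,Z)$. Then $x\cdot y=\pm\rho(x)\cup y$ for all $M\in\mathcal M$ and all homogeneous $y\in\rH^*(H,M)$.
\end{lem}

\begin{proof}
The forgetful functor from $\mathcal M$ to $H$-modules is exact and has the exact left adjoint $Z\otimes-$. Hence $\rH^*(H,M)=\Ext^*_{\mathcal M}(Z,M)$, and this is a universal $\delta$-functor on $\mathcal M$.

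Both $y\mapsto x\cdot y$ and $y\mapsto\rho(x)\cup y$ are natural in $M$ and commute with connecting maps up to the usual signs. By universality it is enough to compare them on $\rH^0(H,M)=\Hom_{\mathcal M}(Z,M)$. By naturality it is then enough to compare them on $1\in\rH^0(H,Z)$, where they agree by definition.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $G$ be as in Case A or Case B, and let $H$ be a subgroup of $G$. The following are equivalent.
\begin{enumerate}
\item The group scheme $\bH$ has finitely generated invariants.
\item For every Frobenius finite $H$-algebra $A$, the algebra $\rH^*(H,A)$ is finitely generated and left noetherian, and $\rH^*(H,M)$ is a finitely generated module over it for every finitely generated equivariant $A$-module $M$.
\end{enumerate}
In particular, (2) holds for $H=G$. It holds for quantum $\GL_n$ for every $n$, every $\ell$ and in every characteristic.
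\end{thm}

\begin{proof}
Suppose (2) holds, and let $Z$ be a finitely generated commutative $\bH$-algebra. Then $Z^{\bH}=\rH^0(H,Z)$ is a quotient of $\rH^*(H,Z)$, so it is finitely generated.

Suppose (1) holds, and choose $Z\to A$ as in Definition \ref{def:ff}. Then $M$ is finitely generated over the noetherian ring $Z$. Since $P$ is finite dimensional, the $Z$-submodule $(M\otimes P^*)^{H_1}$ of $M\otimes P^*$ is finitely generated. By \eqref{eq:C}, $C(M)$ is a finitely generated module over the finitely generated commutative $\bH$-algebra $Z\otimes\Sigma$.

Let $C'\subseteq C(M)$ be the submodule of cycles and let $C''=C(M)/C'$. Both are finitely generated equivariant $Z\otimes\Sigma$-modules, and both have zero differential. Their hypercohomology is therefore their ordinary cohomology with the total grading. By Theorem \ref{thm:TvdK}, the algebra $\mathcal R$ is finitely generated and noetherian, and the outer terms of the exact sequence
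\[
\rH^*(\bH,C')\to\mathbb H^*(\bH,C(M))\to\rH^*(\bH,C'')
\]
are noetherian $\mathcal R$-modules. By Proposition \ref{prop:hyper}, $\rH^*(H,M)$ is a noetherian $\mathcal R$-module. The same applies to $M=A$.

By Lemma \ref{lem:cup}, $\mathcal R$ acts on these modules through cup products with the images of the classes $\rho(x)$ in $\rH^*(H,A)$. So $\rH^*(H,A)$ is generated as an algebra by the images of finitely many generators of $\mathcal R$, together with finitely many $\mathcal R$-module generators. Moreover, every graded $\rH^*(H,A)$-submodule of $\rH^*(H,M)$ is an $\mathcal R$-submodule, hence finitely generated. Taking $M=A$ shows that every graded left ideal of $\rH^*(H,A)$ is finitely generated, so this nonnegatively graded algebra is left noetherian.
\end{proof}

A subgroup $H$ is \emph{finite} if $\cO(H)$ is finite dimensional, or equivalently if $\bH$ is a finite group scheme. In positive characteristic the basic examples are the Frobenius--Lusztig kernels, which are the preimages in $G$ of the Frobenius kernels of $\bG$.

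\begin{cor}\label{cor:finite}
Let $H$ be a finite subgroup of $G$. Then $\rH^*(H,k)$ is a finitely generated algebra, and $\Ext^*_H(M,N)$ is a finitely generated module over it for all finite dimensional $H$-modules $M$ and $N$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to the algebra $A=k$ and the module $N\otimes M^*$.
\end{proof}

The second application concerns the composites of polynomial functors with the Frobenius twist. Let $H$ be quantum $\GL_n$ for any $n$, with defining module $V$. For a strict polynomial functor $U$, write $U^{[1]}$ for the Frobenius twist of $U(k^n)$.

\begin{cor}\label{cor:functors}
Let $F,F'$ be quantum polynomial functors on $1$-Hecke pairs, and let $U,U'$ be strict polynomial functors. Then the series
\[
\sum_{i,a,b\geq0}\dim\Ext^i_H\Big(F(V)\otimes(\Gamma^a\circ U)^{[1]},\ F'(V)\otimes(\Sym^b\circ\, U')^{[1]}\Big)\,t^ix^ay^b
\]
is a rational function.
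\end{cor}

\begin{proof}
Let $Z=\Sym(U(k^n)^*)\otimes\Sym(U'(k^n))$, with its natural bigrading. The direct sum of the $\Ext$ groups is $\rH^*(H,M)$ for the finitely generated equivariant $Z$-module $M=Z\otimes F'(V)\otimes F(V)^*$. By the proof of Theorem \ref{thm:main}, it is a finitely generated trigraded module over $\mathcal R$. The algebra $\mathcal R$ is finitely generated and graded commutative, and its part of degree $(0,0,0)$ is $k$. The Hilbert--Serre theorem gives the result.
\end{proof}

\section{Remarks on the hypotheses}\label{sec:remarks}

\begin{rem}
In Case B, the assumption on the characteristic is used only to find the submodule $W\subset\fm$ complementary to $\fm^2$. The proof works whenever such a submodule exists. The assumptions on $\ell$ are used only in Proposition \ref{prop:facts} and Lemma \ref{lem:weights}. Outside Case A, we have not proved Theorem \ref{thm:main} in the excluded characteristics or at the excluded orders.
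\end{rem}

\begin{rem}
We have not proved the conjecture of Etingof and Ostrik for arbitrary finite dimensional Hopf algebras. Our argument needs the Hopf algebra to come from a subgroup of a quantum group whose reflection equation algebra is regular at the identity. Every finite group scheme embeds in some $\GL_n$, but we know of no such embedding theorem for Hopf algebras.
\end{rem}

\end{document}
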